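\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}

\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}

\title{The homotopy type of the solution spaces of the constant scalar curvature and Einstein constraint equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, on every closed manifold of dimension at least three, the space of metrics of constant positive scalar curvature is weakly homotopy equivalent to the space of all metrics of positive scalar curvature. The space of unit volume metrics of constant scalar curvature, of any sign, is weakly contractible. We also treat the vacuum Einstein constraint equations, without assuming constant mean curvature. Their solution space is weakly contractible if the cosmological constant is negative. If the constant is positive, it is weakly equivalent to the space of data satisfying the strict dominant energy condition. For every cosmological constant, the expanding solutions form a weakly contractible space.
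\end{abstract}

\section{Introduction and statement of the results}

Gluing shows that the equation $R_g=\mathrm{const}$ has a great many solutions when the constant is positive. They arise from connected sums at points \cite{Joy}, along submanifolds of codimension at least three \cite{Maz}, and with long chains of spheres \cite{Kob,Pol}. Similar constructions solve the Einstein constraint equations \cite{Maz2}. These methods produce solutions close to a degenerate configuration, and do not say how the solutions fit together. For instance, can a glued metric be joined to a minimizer of the Yamabe functional through metrics of constant scalar curvature?

\medskip

In this paper we answer this question, together with its analogue for families of any dimension. The only obstructions are those already present for the corresponding inequality. No nondegeneracy assumption is needed.

\medskip

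Let us recall what is known. For a negative constant each conformal class contains at most one solution, and Lohkamp \cite{Loh1} proved that the solution space is contractible. For a positive constant, much is known about the \emph{inequality} $R_g>0$. The space it defines is invariant under suitable surgeries \cite{Che,Wal,EF}, is empty or contractible in dimension three \cite{BK} (see also \cite{Mar}), and has many nonzero homotopy groups in high dimensions \cite{BER}. The solution of the Yamabe problem shows that every component of this space contains a metric of constant scalar curvature. It does not apply to families, because solutions in a conformal class are not unique, and may even form a noncompact set \cite{BM}. For the constraint equations, the conformal method parametrizes the solutions of constant mean curvature \cite{Ise}, and connectedness theorems hold for time-symmetric or maximal asymptotically flat data \cite{SW,Mar}. For general mean curvature this parametrization breaks down \cite{Max}. We know of no earlier determination of the homotopy types considered below.

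\medskip

Throughout, $M$ is a closed connected manifold of dimension $n\geq3$, and spaces of tensors carry the $C^\infty$ topology. Let $\cR^+(M)$, $\cR^{\geq0}(M)$ and $\cR_f(M)$ be the spaces of metrics with $R_g>0$, $R_g\geq0$ and $R_g=f$. Let $\cC(M)$ be the space of unit volume metrics of constant scalar curvature, and let $\cC_s(M)\subset\cC(M)$ be the subset where $R_g>s$.

\begin{teor}\label{A}
The following statements hold.
\begin{enumerate}
\item[(i)] For every positive smooth function $f$, in particular for every positive constant, the inclusion $\cR_f(M)\to\cR^+(M)$ is a weak homotopy equivalence.
\item[(ii)] For every $s\geq0$, the inclusion $\cC_s(M)\to\cR^+(M)$ is a weak homotopy equivalence.
\item[(iii)] The inclusion $\cR_0(M)\to\cR^{\geq0}(M)$ is a weak homotopy equivalence.
\item[(iv)] The space $\cC(M)$ is weakly contractible.
\end{enumerate}
\end{teor}

By (ii), the homotopy type of the superlevel sets of the total scalar curvature on $\cC(M)$ never changes at a positive level. So a change of homotopy type of these sets cannot be used to detect positive Einstein metrics. Combining the theorem with the results on $\cR^+(M)$ quoted above gives the following.

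\begin{cor}
Let $c>0$ be a constant.
\begin{enumerate}
\item[(i)] If $M$ is an orientable three-manifold, then $\cR_c(M)$ is empty or weakly contractible.
\item[(ii)] If $M'$ is the generalized connected sum of $M$ and $S^n$ along a framed sphere $S^k$, with $2\leq k\leq n-3$, then $\cR_c(M')$ and $\cR_c(M)$ are weakly homotopy equivalent.
\end{enumerate}
\end{cor}

Indeed, the same assertions for $\cR^+$ are the theorems of Bamler--Kleiner \cite{BK} and of Chernysh and Walsh \cite{Che,Wal,EF}.

\medskip

An \emph{initial data set} is a pair $z=(g,k)$ consisting of a metric and a symmetric $2$-tensor. Its constraints are
\[
\Phi(z)=(\rho,J),\qquad \rho=\tfrac12\bigl(R_g-|k|_g^2+(\tr_gk)^2\bigr),\qquad J=\dv_gk-d\tr_gk .
\]
For $\Lambda\in\mathbb R$, let $\cV_\Lambda(M)$ be the space of vacuum data, defined by $\Phi(z)=(\Lambda,0)$. Let $\cD^+(M)$ be the space of data satisfying the strict dominant energy condition $\rho>|J|_g$.

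\begin{teor}\label{B}
The following statements hold.
\begin{enumerate}
\item[(i)] If $\Lambda>0$, the inclusion $\cV_\Lambda(M)\to\cD^+(M)$ is a weak homotopy equivalence.
\item[(ii)] If $\Lambda<0$, then $\cV_\Lambda(M)$ is weakly contractible.
\item[(iii)] For every $\Lambda$, including $\Lambda=0$, the subset of $\cV_\Lambda(M)$ on which $\tr_gk>0$ everywhere is weakly contractible.
\end{enumerate}
\end{teor}

In particular, the nonzero homotopy classes of $\cD^+(M)$ found by Gl\"ockle \cite{Glo} are represented by families of vacuum solutions. Both theorems follow from one statement: the energy of a compact family of data can be lowered, exactly and continuously, by a prescribed amount.

\begin{teor}\label{C}
Let $X$ be a compact metric space and let $\ep>0$. For $x\in X$, let $z_x=(g_x,k_x)$ be initial data, and let $S_x=(\sigma_x,j_x)$ consist of a smooth function and a smooth $1$-form with $\sigma_x>|j_x|_{g_x}$. Assume that both depend continuously on $x$. Then there is a continuous family of data $Z(x,\tau)=(G,K)$, for $(x,\tau)\in X\times[0,1]$, such that
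\[
Z(x,0)=z_x,\qquad \Phi\bigl(Z(x,\tau)\bigr)=\Phi(z_x)-\tau S_x,\qquad \Vol(G)=\Vol(g_x),
\]
\[
\|G-g_x\|_{C^0}+\|\tr_GK-\tr_{g_x}k_x\|_{C^0}<\ep .
\]
If $k_x=0$ and $j_x=0$ for all $x$, one can take $K=0$.
\end{teor}

Our strategy is as follows. We add to $z_x$ transverse trace-free waves of frequency $N$, whose average effect is to lower the constraints by $\tau S_x$. We remove the high modes of the remaining error by an elliptic correction, and its finitely many low modes by changing the amplitudes of the waves.

The energy carried by such waves is classical \cite{CB,Bur}. Exact high-frequency solutions have been constructed in various settings; see \cite{Tou,HL}. Lohkamp \cite{Loh2} showed that scalar curvature can be lowered approximately by $C^0$-small deformations. We therefore claim no novelty for the idea of approximating a single data set in this way. Our decomposition of $S_x$ imitates Nash \cite{Nash}. Quadratic terms were used to cancel linear obstructions by Czimek and Rodnianski \cite{CR}.

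The main new point is continuity in $C^\infty$ at $\tau=0$, uniformly in families, which is what the homotopy statements require. The solution spaces are singular at static metrics and at data with symmetries \cite{FM,AMM}, and a family may meet these points in an arbitrary way. There the linearized equation has a cokernel. The waves have amplitude $\sqrt\tau$, so their linear effect on the low modes threatens to exceed the quadratic effect, of order $\tau$, which we control. However, this linear effect decays faster than every power of $N$. We can therefore let $N\to\infty$ as $\tau\to0$, fast enough to make it negligible and slowly enough that the waves still tend to zero in $C^\infty$.

\medskip

The results have two limits. They identify solution spaces with $\cR^+(M)$, $\cR^{\geq0}(M)$ or $\cD^+(M)$, but do not compute these spaces. For $\Lambda=0$ we determine the homotopy type of the expanding solutions only.

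\section{Building the approximate solutions}

Sections 2 to 5 prove Theorem \ref{C}. We omit the index $x$, and all estimates are uniform in $x\in X$. We call the situation in the last sentence of the theorem the \emph{Riemannian case}. In that case $k$, $J$ and all $1$-form unknowns are to be deleted from the formulas.

Fix a reference metric $g_0$, which we use to define norms. Let $\mathbb F=\mathbb R\oplus T^*M$, or $\mathbb F=\mathbb R$ in the Riemannian case. Let $I$ be the automorphism of $\mathbb F$ for which
\begin{equation}\label{I}
\int_M\langle I\theta,w\rangle_g\,dV_g=\int_M\langle\theta,w\rangle_{g_0}\,dV_{g_0}
\end{equation}
for all sections $\theta,w$. Put $b=1/2$ in general and $b=0$ in the Riemannian case.

\begin{lemma}\label{dec}
There are $\delta_0>0$, finitely many coordinate neighborhoods $U_i$, and functions $\psi_i\in C^\infty(U_i)$, all independent of $x$, with the following properties.
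\begin{enumerate}
\item[(i)] Each $\psi_i$ is the first coordinate of a chart on $U_i$. For $i\neq j$, the forms $d\psi_i\pm d\psi_j$ do not vanish on $U_i\cap U_j$.
\item[(ii)] Put $\omega_i=d\psi_i/|d\psi_i|_g$. For every smooth section $S'$ of $\mathbb F$ with $\|S'-S\|_{C^0}<\delta_0$,
\begin{equation}\label{decomp}
S'=\sum_i a_i^2\Bigl(\frac1{16}+\frac{b^2}4,\ \frac b4\,\omega_i\Bigr).
\end{equation}
Here $a_i(p)$ is a smooth function of $(p,g(p),S'(p))$, and $a_i$ is supported in a fixed compact subset of $U_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Riemannian case, take a partition of unity $\sum\chi_i^2=1$ subordinate to charts, and set $a_i=4\chi_i\sqrt{S'}$.

In general the right hand side of (\ref{decomp}) is $\frac18\sum a_i^2(1,\omega_i)$. Consider the open set $\mathcal O$ of quadruples $(p,\gamma,\sigma,j)$, where $\gamma$ is an inner product on $T_pM$, $j\in T_p^*M$ and $\sigma>|j|_\gamma$. Our family takes values in a compact subset of $\mathcal O$.

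At a point of $\mathcal O$, the covector $j/\sigma$ is interior to a simplex inscribed in the unit sphere of $\gamma$. Choose $n+1$ functions near $p$ whose differentials at $p$ are its vertices. Near the given point of $\mathcal O$, the corresponding vectors $(1,\omega)$ form a basis, in which $(\sigma,j)$ has smooth positive coefficients. Their square roots are smooth. Patching them with a finite partition of unity $\sum\chi_\nu^2=1$ on a neighborhood of the compact set gives (ii).

Finally, shrink the $U_i$ slightly, and multiply the $\psi_i$ by positive constants so that $\inf|d\psi_j|>\sup|d\psi_i|$ for $i<j$. This gives (i) and does not change the $\omega_i$.
\end{proof}

On $U_i$, apply the Gram--Schmidt process for $g$ to the first three coordinate differentials. This is where we use $n\geq3$. We obtain orthonormal forms $\omega_i,\alpha_i,\alpha_i'$. The tensor $e_i=(\alpha_i\otimes\alpha_i-\alpha_i'\otimes\alpha_i')/\sqrt2$ satisfies
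\begin{equation}\label{TT}
|e_i|_g=1,\qquad \tr_ge_i=0,\qquad e_i(\omega_i^\sharp,\cdot)=0 .
\end{equation}

Let $E$ be a finite dimensional space of smooth sections of $\mathbb F$, to be chosen in Lemma \ref{inv}. Let $B\subset E$ be a closed ball about $0$, of radius $\delta\leq1$, on which $\|I\theta\|_{C^0}<\delta_0$. For $\theta\in B$, let $a_i$ be the amplitudes associated with $S'=S+I\theta$. For a large real number $N$ put
\[
h_N=\sum_i\frac{a_i\sin(N\psi_i)}{N\,|d\psi_i|_g}\,e_i,\qquad
\kappa_N=b\sum_ia_i\cos(N\psi_i)\,e_i .
\]
For $t\in[0,1]$, our approximate solution is
\[
z_N=(g_N,k_N)=(g+t\,h_N,\ k+t\,\kappa_N).
\]
Eventually we shall take $t=\sqrt\tau$.

\section{Estimate of the constraints}

Call a family of tensor fields $c_N$, depending on $(x,t,\theta)$, \emph{oscillating with mean $\bar c$} if
\[
c_N=\bar c+\sum_\varphi\bigl(A_\varphi\cos N\varphi+A'_\varphi\sin N\varphi\bigr)+N^{-1}d_N .
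\]
Here $\varphi$ runs over the phases $\psi_i$, $2\psi_i$ and $\psi_i\pm\psi_j$ with $i<j$. The smooth fields $\bar c$, $A_\varphi$, $A'_\varphi$ are independent of $N$, and the last two have compact support in the domain of $\varphi$. We require these three fields to be bounded in $C^1$, and $d_N$ to be bounded in $C^0$, together with each of their derivatives in $(t,\theta)$. By Lemma \ref{dec}(i) no phase has a critical point. Hence $\bar c$ is the limit of $c_N$ in the sense of distributions.

Let $\nabla$ be the connection of $g$. We have $h_N=O(N^{-1})$, and
\[
\nabla h_N=\sum_ia_i\cos(N\psi_i)\,\omega_i\otimes e_i+O(N^{-1})
\]
is oscillating with mean zero, as is $\kappa_N$.

\begin{lemma}\label{mean}
The section $\Phi(z_N)$ is oscillating with mean $\Phi(z)-t^2(S+I\theta)$.
\end{lemma}

\begin{proof}
Let $T$ be the difference between the connections of $g_N$ and $g$. With tensor indices $p,q,l,m$, we have
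\begin{align}
R_{g_N}&=g_N^{pq}\bigl(\mathrm{Ric}(g)_{pq}+\nabla_lT^l_{pq}-\nabla_pT^l_{lq}+T^l_{lm}T^m_{pq}-T^l_{pm}T^m_{lq}\bigr),\label{R}\\
J(z_N)_p&=g_N^{ql}\bigl(\nabla_q(k_N)_{lp}-T^m_{ql}(k_N)_{mp}-T^m_{qp}(k_N)_{lm}\bigr)-\nabla_p\tr_{g_N}k_N .\label{J}
\end{align}
Expand in powers of $N$. The only terms of order $N$ are the leading terms of $\dv\dv h_N-\Delta\tr h_N$ and of $\dv\kappa_N-d\tr\kappa_N$. They vanish by (\ref{TT}). The terms of order one are polynomials of degree at most two in the $\sin N\psi_i$ and $\cos N\psi_i$, and the rest is $O(N^{-1})$. So $\Phi(z_N)$ is oscillating, and it remains to compute its limit as a distribution.

In (\ref{R}) and (\ref{J}), move the derivative from $T$ and from $k_N$ onto $g_N^{-1}$. The resulting total derivatives converge to their values at $t=0$. This is because $g_N\to g$ and $\tr_{g_N}k_N\to\tr_gk$ uniformly, while $T$ and $\kappa_N$ are bounded and tend weakly to zero. The other terms which are linear in the waves have mean zero, and so do products of two different waves.

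It therefore suffices to consider the quadratic terms of a single wave. Write $t\nabla h_N\approx s\,\omega\otimes e$ and $t\kappa_N=bs\,e$, where $s=ta\cos N\psi$. In an orthonormal frame, to leading order,
\[
T^l_{pq}=\frac s2\,(\omega_pe_{lq}+\omega_qe_{lp}-\omega_le_{pq}),\qquad T^l_{lq}=0,\qquad T^l_{pp}=0 .
\]
The quadratic terms of (\ref{R}) are
\[
s\,\omega_le_{pq}T^l_{pq}-T^l_{pm}T^m_{lp}=-\frac{s^2}2+\frac{s^2}4=-\frac{s^2}4 .
\]
The term $-|k_N|^2$ contributes $-b^2s^2$. The only nonzero quadratic term of (\ref{J}) is
\[
-bs\,T^m_{qp}e_{qm}=-\frac b2\,s^2\omega_p .
\]
Since $s^2$ has mean $t^2a^2/2$, the wave changes the mean of $\Phi$ by $-t^2a^2(\frac1{16}+\frac{b^2}4,\frac b4\omega)$. Now sum over the waves and use (\ref{decomp}).
\end{proof}

Oscillating errors are small only in a weak norm. Let $Y$ be the space of distributional sections of the form $\dv F_1+F_0$, with $F_1\in C^{0,1/2}$ and $F_0\in C^0$. Its norm is the infimum of $\|F_1\|_{C^{0,1/2}}+\|F_0\|_{C^0}$ over all such representations.

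\begin{lemma}\label{weak}
If $c_N$ is oscillating with mean $\bar c$, then for every tensor field $H$ of class $C^{0,1/2}$,
\[
\|(c_N-\bar c)\,H\|_Y\leq CN^{-1/2}\|H\|_{C^{0,1/2}} .
\]
The same estimate holds for each derivative of $c_N-\bar c$ in $(t,\theta)$.
\end{lemma}

\begin{proof}
It suffices to estimate $Ae^{\mathrm iN\varphi}H$ when $\|H\|_{C^{0,1/2}}=1$. Mollifying at scale $1/N$ gives $H'$, bounded in $C^{0,1/2}$, with
\[
\|H-H'\|_{C^0}\leq CN^{-1/2},\qquad \|H'\|_{C^1}\leq CN^{1/2}.
\]
With $\xi=\nabla\varphi/|\nabla\varphi|^2$,
\[
Ae^{\mathrm iN\varphi}H'=\dv\Bigl(\frac{e^{\mathrm iN\varphi}}{\mathrm iN}\,\xi\otimes AH'\Bigr)-\frac{e^{\mathrm iN\varphi}}{\mathrm iN}\dv(\xi\otimes AH').
\]
The field under the first divergence is $O(N^{-1/2})$ in $C^{0,1/2}$. The last term is $O(N^{-1/2})$ in $C^0$.
\end{proof}

\section{Analysis of the corrected equation}

\subsection{The elliptic correction}

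Let $w=(w^0,W)$ be a section of $\mathbb F$ in the unit ball of $C^{1,1/2}$. Let $\mathcal LW$ be the $g$-trace-free part of $\nabla W+(\nabla W)^T$. We look for a solution of the form
\begin{equation}\label{ansatz}
(G,K)=(e^{2u}g_N,\ e^uk'),\qquad k'=k_N-\mathcal LW,\qquad u=w^0+\beta .
\end{equation}
The constant $\beta$ is defined by
\[
e^{n\beta}\int_Me^{nw^0}dV_{g_N}=\Vol(g),
\]
so that $\Vol(G)=\Vol(g)$ automatically.

Write $(\rho_t,J_t)=\Phi(z)-t^2S$ for the prescribed constraints. By the usual formulas for a conformal change, $\Phi(G,K)=(\rho_t,J_t)$ holds if and only if the two expressions
\begin{align*}
F^0&=\rho(g_N,k')-(n-1)\Delta_{g_N}u-\tfrac12(n-1)(n-2)|du|_{g_N}^2-e^{2u}\rho_t,\\
F^1&=J(g_N,k')+(n-1)\,k'(\nabla^{g_N}u,\cdot)-e^uJ_t
\end{align*}
vanish. Put $F_N(t,\theta,w)=I^{-1}(F^0,F^1)\in Y$.

Define $F_\infty(t,\theta,w)$ by using $z$ instead of $z_N$ in these formulas, including the one for $\beta$, and then subtracting $t^2I^{-1}(S+I\theta)$. Thus
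\begin{equation}\label{limit}
F_\infty(t,\theta,0)=-t^2\theta,\qquad F_N(0,\theta,w)=F_\infty(0,\theta,w).
\end{equation}

\begin{prop}\label{conv}
The maps $F_N$ and $F_\infty$ are smooth from $[0,1]\times B\times\{\|w\|_{C^{1,1/2}}<1\}$ to $Y$. Each derivative of $F_\infty$ is bounded. As $N\to\infty$, the difference $F_N-F_\infty$ tends uniformly to zero, and so does each of its derivatives in $(t,\theta,w)$.
\end{prop}

\begin{proof}
The terms of $F^0$ and $F^1$ are of three kinds.

The first kind is $e^{2u}\rho_t$ and $e^uJ_t$. These converge, since $g_N-g=O(N^{-1})$ in $C^0$ together with all its derivatives in $(t,\theta)$.

The second kind is $c_NH(w)$. Here $H(w)$ is a polynomial in $w$ and $\nabla w$, and so is a smooth function of $w$ with values in $C^{0,1/2}$. The coefficient $c_N$ is either $\Phi(z_N)$, or a smooth function of $g_N$ multiplied by at most one of $\nabla g_N$ and $k_N$. In either case $c_N$ is oscillating. Its mean is the corresponding coefficient of $IF_\infty$; for $\Phi(z_N)$ this is Lemma \ref{mean}. So Lemma \ref{weak} applies.

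The third kind is $c_N\nabla^2w$, where $c_N$ is a smooth function of $g_N$. Let $c$ be its value at $g$. Then $c_N-c=O(N^{-1/2})$ in $C^{0,1/2}$, and $\nabla(c_N-c)$ is oscillating with mean zero. We write
\[
(c_N-c)\nabla^2w=\nabla\bigl((c_N-c)\nabla w\bigr)-\nabla(c_N-c)\,\nabla w
\]
and apply Lemma \ref{weak} to the last term.

Differentiation in $(t,\theta,w)$ preserves these three descriptions.
\end{proof}

\subsection{The linear operator on high modes}

Let $P_t=D_wF_\infty(t,\theta,0)$. This operator depends neither on $\theta$ nor on the choice of $E$. We have
\[
IP_tw=\bigl(-(n-1)\Delta_gw^0,\ -\dv_g\mathcal LW\bigr)+P_t'w ,
\]
where $P_t'$ is the sum of a first order differential operator and a rank one smoothing operator, the latter coming from $\beta$. The principal part is strongly elliptic. Integration by parts and (\ref{I}) give
\begin{equation}\label{gard}
\langle P_tw,w\rangle_{L^2(g_0)}\geq c_0\|w\|_{H^1}^2-C_0\|w\|_{L^2}^2,
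\end{equation}
with positive constants independent of $(x,t)$.

We write $\Pi$ for the $L^2(g_0)$-orthogonal projection onto $E$, and $\Pi^\perp=1-\Pi$. Both act on $C^{1,1/2}$ and on $Y$.

\begin{lemma}\label{inv}
The space $E$ can be chosen so that
\[
\Pi^\perp P_t:\Pi^\perp C^{1,1/2}\longrightarrow\Pi^\perp Y
\]
is an isomorphism, with inverse bounded uniformly in $(x,t)$.
\end{lemma}

\begin{proof}
Let $E$ be spanned by the eigensections of the connection Laplacian of $g_0$ with eigenvalue at most $2C_0/c_0$. If $\Pi w=0$, the right hand side of (\ref{gard}) is at least $\frac{c_0}2\|w\|_{H^1}^2$.

Let $f\in\Pi^\perp Y\subset H^{-1}$. By the Lax--Milgram theorem, $\Pi^\perp P_tw=f$ has a unique solution in $\Pi^\perp H^1$, and $\|w\|_{H^1}\leq C\|f\|_Y$. Then $P_tw-f$ is an element of $E$ of norm at most $C\|f\|_Y$. The Schauder estimates for elliptic systems in divergence form \cite[Chapter 5]{GM} give $\|w\|_{C^{1,1/2}}\leq C\|f\|_Y$.
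\end{proof}

We fix this $E$, and then the ball $B$ of Section 2.

\subsection{The effect on low modes}

\begin{lemma}\label{low}
Let $\eta_1,\dots,\eta_m$ be an orthonormal basis of $E$. There are smooth sections $y_1,\dots,y_m$, bounded in every $C^j$ uniformly in $x$, with the following property. If $\Pi w=0$ and $\Pi^\perp(P_0w+f)=0$, then
\[
\langle P_0w+f,\eta_l\rangle_{L^2(g_0)}=\langle f,y_l\rangle_{L^2(g_0)} .
\]
\end{lemma}

\begin{proof}
The adjoint $P_0^*$ also satisfies (\ref{gard}). So there is $y_l$ with $\Pi y_l=\eta_l$ and $P_0^*y_l\in E$. Elliptic regularity gives the uniform bounds.

Since $P_0w+f\in E$, it has the same pairing with $\eta_l$ and with $y_l$. Moreover $\langle P_0w,y_l\rangle=\langle w,P_0^*y_l\rangle=0$.
\end{proof}

\section{The nonlinear fixed point argument}

We solve $F_N=0$ first modulo $E$, and then in $E$.

\medskip

\emph{The high modes.} By (\ref{limit}), $w=0$ solves $\Pi^\perp F_\infty(t,\theta,w)=0$ for all $(t,\theta)$. By Proposition \ref{conv} and Lemma \ref{inv}, there are $r_0>0$ and $N_0$ such that, for $N\geq N_0$, the map
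\[
w\longmapsto w-(\Pi^\perp P_t)^{-1}\Pi^\perp F_N(t,\theta,w)
\]
is a contraction of the closed ball of radius $r_0$ in $\Pi^\perp C^{1,1/2}$. Its fixed point $w_N(t,\theta)$ is smooth in $(t,\theta)$ and continuous in $(x,N)$.

Differentiate the equation $\Pi^\perp F_N(t,\theta,w_N)=0$ and use Proposition \ref{conv}. By induction on the number of derivatives,
\begin{equation}\label{wN}
w_N\longrightarrow0\quad\text{in }C^3\bigl([0,1]\times B;\,C^{1,1/2}\bigr)\quad\text{as }N\to\infty .
\end{equation}
By uniqueness, $w_N(0,\theta)=0$.

\medskip

\emph{The low modes.} It remains to find a zero of
\[
r_N(t,\theta)=\Pi F_N\bigl(t,\theta,w_N(t,\theta)\bigr)\in E .
\]
We have $r_N(0,\theta)=0$. By Proposition \ref{conv}, (\ref{limit}) and (\ref{wN}), the function $r_N+t^2\theta$ tends to zero in $C^3([0,1]\times B)$. Taylor's formula in $t$ gives
\begin{equation}\label{taylor}
r_N(t,\theta)=-t^2\theta+t\,\ell_N(\theta)+t^2q_N(t,\theta),\qquad \sup_{x,t}\|q_N(t,\cdot)\|_{C^1(B)}\longrightarrow0,
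\end{equation}
where $\ell_N=\partial_tr_N(0,\cdot)$.

\begin{lemma}\label{rapid}
For every $j$, we have $\|\ell_N\|_{C^1(B)}\leq C_jN^{-j}$.
\end{lemma}

\begin{proof}
Put $\dot w=\partial_tw_N(0,\theta)$ and $f=\partial_tF_N(0,\theta,0)$. Then
\[
\Pi\dot w=0,\qquad \Pi^\perp(P_0\dot w+f)=0,\qquad \ell_N=\Pi(P_0\dot w+f).
\]
By Lemma \ref{low}, the components of $\ell_N$ are $\langle f,y_l\rangle$.

Since $\tr_gh_N=0$, we have $\partial_t\beta=0$ at $t=0$. The prescribed constraints have zero $t$-derivative there. Hence $If=D\Phi_z(h_N,\kappa_N)$, which is linear in the waves. It is a finite sum of terms $N^\nu A\cos N\psi_i$ and $N^\nu A\sin N\psi_i$, with $|\nu|\leq1$. The coefficients $A$ have compact support in $U_i$, and they and their $\theta$-derivatives are bounded in every $C^j$.

The sections $y_l$ are bounded in every $C^j$, and $d\psi_i\neq0$. Repeated integration by parts therefore proves the lemma.
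\end{proof}

\emph{The choice of the frequency.} Increase $N_0$ so that $\|q_N(t,\cdot)\|_{C^1(B)}\leq\delta/4$ for all $N\geq N_0$. By Lemma \ref{rapid} there is a continuous, positive, strictly decreasing function $\lambda(N)$ which bounds $\sup_x\|\ell_N\|_{C^1(B)}$ and decays faster than every power of $N$. For $t\in(0,1]$, let $N(t)$ be the least $N\geq N_0$ such that
\[
\lambda(N)\leq\delta t/4 .
\]
The function $N(t)$ is continuous. For small $t$ equality holds, and so
\begin{equation}\label{slow}
t\,N(t)^j=\frac4\delta\,\lambda\bigl(N(t)\bigr)N(t)^j\longrightarrow0\quad\text{as }t\to0,\ \text{for every }j .
\end{equation}

With $N=N(t)$, formula (\ref{taylor}) turns the equation $r_N=0$ into
\[
\theta=t^{-1}\ell_N(\theta)+q_N(t,\theta).
\]
The right hand side has $C^1(B)$ norm at most $\delta/2$, so it is a contraction of $B$. Its fixed point $\theta(x,t)$ is continuous on $X\times(0,1]$.

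Insert this $\theta$ and $w=w_{N(t)}(t,\theta)$ in (\ref{ansatz}), with $t=\sqrt\tau$. This defines $Z(x,\tau)$ for $\tau>0$, and we set $Z(x,0)=z_x$. The constraints and the volume have the required values. In the Riemannian case $K=0$.

\medskip

\emph{Regularity and continuity.} The equation $F_N=0$ has a linear principal part in $w$, with smooth coefficients. It is elliptic for large $N_0$, since $g_N$ is $C^0$-close to $g$. The other terms are smooth functions of $(u,w,\nabla w)$. By Schauder theory $w$ is smooth, and it is bounded in every $C^j$ whenever $z_N$ ranges over a set which is bounded in $C^\infty$. Since $w$ is continuous in $C^{1,1/2}$, interpolation shows that $Z$ is continuous in $C^\infty$ for $\tau>0$.

As $t\to0$, we have $\|z_{N(t)}-z\|_{C^j}\leq C_j\,tN(t)^j$, which tends to zero by (\ref{slow}). Moreover $\|w\|_{C^{1,1/2}}\leq Ct$, by (\ref{wN}) and $w_N(0,\theta)=0$. The same bounds and interpolation give $w\to0$ in $C^\infty$. Hence $Z$ is continuous at $\tau=0$.

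Finally $\tr_g\kappa_N=0$, so both $G-g$ and $\tr_GK-\tr_gk$ are $O(N^{-1}+\|w\|_{C^1})$ in $C^0$. By (\ref{wN}), the sum of their norms is less than $\ep$ if $N_0$ is large enough. This proves Theorem \ref{C}. \qed

\section{The topology of the solution spaces}

Let $D$ be a closed unit ball of any dimension. We use two standard criteria. An inclusion $\mathcal A\subset\mathcal B$ is a weak equivalence if every map $(D,\partial D)\to(\mathcal B,\mathcal A)$ is homotopic, relative to $\partial D$, to a map into $\mathcal A$. A space is weakly contractible if every map from $\partial D$ to it extends to $D$. We include the case where $D$ is a point.

Call a family on $D$ \emph{collared} if it is independent of $|x|$ on the collar $\{|x|\geq1/2\}$. Any family can be made collared by a homotopy relative to $\partial D$. We put
\[
\tau(x)=\min\{1,\,2-2|x|\}.
\]

Theorem \ref{C} will be used as follows. Suppose that a family on $D$ satisfies
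\begin{equation}\label{form}
\Phi(z_x)=T_x+\tau(x)S_x ,
\end{equation}
where $S_x$ is continuous and $\sigma_x>|j_x|_{g_x}$ on all of $D$. Then $Z(x,\mu\tau(x))$, for $\mu\in[0,1]$, is a volume preserving homotopy relative to $\partial D$. Its constraints are $T_x+(1-\mu)\tau(x)S_x$, so at $\mu=1$ they equal $T_x$. We call this \emph{lowering the family to $T_x$}. For metrics we use the Riemannian case, in which $\Phi=R_g/2$.

\subsection{Constant scalar curvature}

Write $L_g=-\frac{4(n-1)}{n-2}\Delta_g+R_g$ and $p=\frac{2n}{n-2}$. The metric $u^{4/(n-2)}g$ has scalar curvature $u^{1-p}L_gu$ and volume $\int u^p\,dV_g$. To prove part (ii) of Theorem \ref{A}, we need a version for families of Kobayashi's observation \cite{Kob} that one can add volume while keeping a positive lower bound on the scalar curvature.

\begin{lemma}\label{vol}
Let $g_x$, $x\in D$, be a family in $\cR^+(M)$, and let $s',A>0$. There is a continuous family of positive smooth functions $v_x$ such that
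\[
L_{g_x}v_x>s'v_x^{p-1},\qquad \int_Mv_x^p\,dV_{g_x}\geq A .
\]
\end{lemma}

\begin{proof}
Let $r^2$ be a smooth function which equals the squared $g_0$-distance to a fixed point near that point, and is positive elsewhere. For small $\epsilon>0$ put $\varpi=(r^2+\epsilon^2)^{1/2}$, and solve
\[
L_{g_x}v_x=\varpi^{-(n+2)/2}.
\]
Since $R_{g_x}>0$, the Green function of $L_{g_x}$ is positive. It is comparable to the distance raised to the power $2-n$, uniformly in $x$. As $2<\frac{n+2}2<n$, it follows that $v_x$ is comparable to $\varpi^{-(n-2)/2}$, uniformly in $x$ and $\epsilon$.

Hence $L_{g_x}v_x\geq c\,v_x^{p-1}$ and $\int v_x^p\geq c\log(1/\epsilon)$, with $c>0$ independent of $x$ and $\epsilon$. Multiply $v_x$ by a small constant depending only on $c$ and $s'$, and then choose $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(i) Let $g_x$ be a collared family in $\cR^+(M)$, with $R_{g_x}=f$ on the collar. Choose $A>0$ so that $(1+A)R_{g_x}>f$ for all $x$. Deform $g_x$ by scaling to $(1+A\tau(x))^{-1}g_x$. The new scalar curvature minus $f$ equals $\tau(x)Af$ on the collar, and is positive inside it. So (\ref{form}) holds with $T_x=f/2$. Lowering the family keeps $R\geq f>0$ and ends in $\cR_f(M)$.

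\smallskip

(ii) Let $g_x$ be a collared family in $\cR^+(M)$ which lies in $\cC_s(M)$ on the collar. We first deform it, relative to $\partial D$, to a family of unit volume metrics with $R>s$. If $s=0$ it is enough to rescale.

If $s>0$, choose $s'>s$ such that $R_{g_x}>s'$ on the collar. Choose $A$ so large that
\[
\max\{(1-\tau)^p,\ \tau^pA\}>(s/s')^{n/2}\qquad\text{for all }\tau\in[0,1].
\]
With $v_x$ as in Lemma \ref{vol}, put $u_x=1-\tau(x)+\tau(x)v_x$. The inequality $L_{g_x}u>s'u^{p-1}$ defines a convex set of positive functions. This set contains $v_x$ for all $x$, and contains $1$ when $x$ is in the collar. Hence it always contains $u_x$.

So $u_x^{4/(n-2)}g_x$ has $R>s'$ and volume greater than $(s/s')^{n/2}$. After rescaling to unit volume it has $R>s$. Linear interpolation between $1$ and $u_x$, followed by scaling, is a homotopy in $\cR^+(M)$ relative to $\partial D$.

Make the new family collared again, and put
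\[
c_x=\min_MR_{g_x}-\gamma\,\tau(x),
\]
with $\gamma>0$ so small that $c_x>s$ for all $x$. Then $R_{g_x}-c_x$ equals $\gamma\tau(x)$ on the collar and is at least $\gamma$ inside it. So we can lower the family to $T_x=c_x/2$. This preserves the volume, keeps $R>s$, and ends in $\cC_s(M)$.

\smallskip

(iii) Let $g_x$ be a family in $\cR^{\geq0}(M)$ which is scalar flat on $\partial D$. Let $\lambda_x\geq0$ be the first eigenvalue of $L_{g_x}$, and let $u_x>0$ be the first eigenfunction with mean value one. Both are continuous in $x$. On $\partial D$ we have $\lambda_x=0$ and $u_x=1$.

Linear interpolation of the conformal factor from $1$ to $u_x$ preserves $R\geq0$. It ends with the scalar curvature $\lambda_xu_x^{-4/(n-2)}$. This has the form (\ref{form}) with $T_x=0$, provided $\tau(x)$ is replaced by $\lambda_x/(1+\max_D\lambda)$, which also vanishes on $\partial D$. Lowering the family keeps $R\geq0$ and ends in $\cR_0(M)$.

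\smallskip

(iv) A map $\partial D\to\cC(M)$ extends, by linear interpolation and rescaling, to a collared family of unit volume metrics on $D$. Put $c_x=\min_MR_{g_x}-\tau(x)$, and lower the family to $T_x=c_x/2$ as in (ii). The result is an extension with values in $\cC(M)$.
\end{proof}

\subsection{The constraint equations}

\begin{proof}[Proof of Theorem \ref{B}]
For a constant $\alpha>0$, the scaling $(g,k)\mapsto(\alpha^2g,\alpha k)$ multiplies both $\rho$ and $|J|_g$ by $\alpha^{-2}$.

\smallskip

(i) Let $z_x$ be a collared family in $\cD^+(M)$ which lies in $\cV_\Lambda(M)$ on the collar. Scale it with $\alpha^{-2}=1+A\tau(x)$. On the collar its constraints become $(\Lambda,0)+\tau(x)(A\Lambda,0)$. Inside the collar, $\rho-|J|_g>\Lambda$ if $A$ is large. So (\ref{form}) holds with $T_x=(\Lambda,0)$.

Lower the family, choosing $\ep$ so small that $\sigma_x>|j_x|_G$ throughout. The homotopy stays in $\cD^+(M)$ and ends in $\cV_\Lambda(M)$.

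\smallskip

(ii) Extend a map $\partial D\to\cV_\Lambda(M)$ to a collared family of arbitrary data on $D$, by linear interpolation. Scale it with $\alpha^2=1+A\tau(x)$. On the collar $J=0$ and
\[
\rho-\Lambda=\tau(x)\,\frac{A|\Lambda|}{1+A\tau(x)} .
\]
Inside the collar, $\rho-|J|_g>\Lambda$ for large $A$, because $\Lambda<0$. Lowering the family to $(\Lambda,0)$ gives an extension with values in $\cV_\Lambda(M)$.

\smallskip

(iii) Consider a map from $\partial D$ to the vacuum data with $\tr_gk>0$. Extend it to a collared family of arbitrary data with $\tr_gk>0$. To do so, interpolate $g$, $k$ and the desired trace separately, and then correct the trace by adding a multiple of $g$ to $k$.

Replace $k$ by $k+A\tau(x)g$. This leaves $J$ unchanged, and increases $\rho$ by
\[
\tau(x)\Bigl((n-1)A\tr_gk+\frac{n(n-1)}2A^2\tau(x)\Bigr).
\]
The expression in parentheses is positive on all of $D$. For large $A$ we have $\rho-|J|_g>\Lambda$ inside the collar. Hence (\ref{form}) holds with $T_x=(\Lambda,0)$.

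Lower the family, with $\ep$ smaller than the minimum of $\tr_gk$ over $D\times M$. The result is an extension by vacuum data with positive mean curvature.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMM} J. Arms, J. Marsden, V. Moncrief, \emph{The structure of the space of solutions of Einstein's equations II}, Ann. Physics 144 (1982).

\bibitem{BK} R. Bamler, B. Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem{BER} B. Botvinnik, J. Ebert, O. Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature}, Invent. Math. 209 (2017).

\bibitem{BM} S. Brendle, F. C. Marques, \emph{Blow-up phenomena for the Yamabe equation II}, J. Differential Geom. 81 (2009).

\bibitem{Bur} G. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989).

\bibitem{Che} V. Chernysh, \emph{On the homotopy type of the space $\mathcal R^+(M)$}, arXiv:math/0405235.

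\bibitem{CB} Y. Choquet-Bruhat, \emph{Construction de solutions radiatives approch\'ees des \'equations d'Einstein}, Comm. Math. Phys. 12 (1969).

\bibitem{CR} S. Czimek, I. Rodnianski, \emph{Obstruction-free gluing for the Einstein equations}, arXiv:2210.09663.

\bibitem{EF} J. Ebert, G. Frenck, \emph{The Gromov--Lawson--Chernysh surgery theorem}, Bol. Soc. Mat. Mex. 27 (2021).

\bibitem{FM} A. Fischer, J. Marsden, \emph{Deformations of the scalar curvature}, Duke Math. J. 42 (1975).

\bibitem{GM} M. Giaquinta, L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem{Glo} J. Gl\"ockle, \emph{On the space of initial values strictly satisfying the dominant energy condition}, Math. Ann. 388 (2024).

\bibitem{HL} C. Huneau, J. Luk, \emph{High-frequency solutions to the Einstein equations}, Classical Quantum Gravity 41 (2024).

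\bibitem{Ise} J. Isenberg, \emph{Constant mean curvature solutions of the Einstein constraint equations on closed manifolds}, Classical Quantum Gravity 12 (1995).

\bibitem{Joy} D. Joyce, \emph{Constant scalar curvature metrics on connected sums}, Int. J. Math. Math. Sci. (2003).

\bibitem{Kob} O. Kobayashi, \emph{Scalar curvature of a metric with unit volume}, Math. Ann. 279 (1987).

\bibitem{Loh1} J. Lohkamp, \emph{The space of negative scalar curvature metrics}, Invent. Math. 110 (1992).

\bibitem{Loh2} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. 313 (1999).

\bibitem{Mar} F. C. Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. 176 (2012).

\bibitem{Max} D. Maxwell, \emph{A model problem for conformal parameterizations of the Einstein constraint equations}, Comm. Math. Phys. 302 (2011).

\bibitem{Maz} L. Mazzieri, \emph{Generalized connected sum construction for constant scalar curvature metrics}, arXiv preprint, 2006.

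\bibitem{Maz2} L. Mazzieri, \emph{Generalized gluing for Einstein constraint equations}, Calc. Var. Partial Differential Equations 34 (2009).

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

\bibitem{Pol} D. Pollack, \emph{Nonuniqueness and high energy solutions for a conformally invariant scalar equation}, Comm. Anal. Geom. 1 (1993).

\bibitem{SW} B. Smith, G. Weinstein, \emph{Quasiconvex foliations and asymptotically flat metrics of non-negative scalar curvature}, Comm. Anal. Geom. 12 (2004).

\bibitem{Tou} A. Touati, \emph{High-frequency solutions to the constraint equations}, Comm. Math. Phys. 402 (2023).

\bibitem{Wal} M. Walsh, \emph{Cobordism invariance of the homotopy type of the space of positive scalar curvature metrics}, Proc. Amer. Math. Soc. 141 (2013).

\end{thebibliography}

\end{document}
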